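\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\KK}{\mathbb K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sn}[1]{\langle #1\rangle}

\begin{document}

\title{A New Approximation Bound for Planar Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A largest forest in the three-graph of triangles of a graph yields a planar
subgraph with at least $4/9$ of the largest possible number of edges. Since
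1996 this has been the best known guarantee for the Maximum Planar Subgraph
problem. We give a deterministic polynomial time algorithm with ratio $13/27$.
Its analysis rests on the kernel of the skew-symmetric matrix in the Pfaffian
Matrix-Tree Theorem of Masbaum and Vaintrob. We also raise from $1/6$ to $2/9$
the ratio for finding a plane subgraph with the most triangular faces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Maximum Planar Subgraph problem asks for a planar subgraph of a given
simple graph $G$ with the largest number of edges. Denote this number by
$\opt(G)$. The standard method of approximating it uses the three-graph
(three-uniform hypergraph) whose edges are the triangles of $G$. Let $\nu$ be
the size of a largest forest in this three-graph, and let $\rho$ be the number
of edges in a spanning forest of $G$. The triangles of such a forest, joined up
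by single edges, form a planar subgraph with $\rho+\nu$ edges. It can be found
in polynomial time, and C\u{a}linescu, Fernandes, Finkler and
Karloff~\cite{CFFK} proved that
\begin{equation}\label{eq:old}
\rho+\nu\ \ge\ \tfrac49\,\opt(G).
\end{equation}

For example, take a plane triangulation with $m$ vertices and insert a vertex
of degree three into each face. The resulting graph is planar and has $3m-4$
vertices and $9m-18$ edges. Each of its triangles contains one of the old
edges, so $\nu\le m-1$ and $\rho+\nu\le 4m-6$. Thus the constant
in~\eqref{eq:old} is sharp, and one needs pieces denser than triangles to do
better.

In this paper we show that $4/9$ is not the best ratio achievable in
polynomial time. Our additional pieces are \emph{diamonds}, that is, pairs of
triangles with a common edge, which we call the \emph{spine}. A badly placed
diamond can destroy more triangles of a largest forest than it is worth, so the
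diamonds have to be selected with care.

The rule is as follows. For a set $A$ of edges, let $\nu(A)$ be the size of a
largest forest of triangles after $A$ has been contracted. Consider $q$
diamonds whose union contains no cycles other than those inside a single
diamond. Let $S$ be the set of their spines, and let $W$ consist of a spanning
tree of each diamond. The family is \emph{admissible} if
\[
\nu(W)=\nu(S).
\]
We add diamonds one at a time while the family stays admissible, and then
complete it by $\nu(W)$ triangles and by single edges. The result is a planar
subgraph with $\rho+2q+\nu(W)$ edges.

Our main result, Theorem~\ref{thm:main}, says that at this point every plane
subgraph of $G$ has at most $10q+4\nu(W)$ triangular faces. It implies that
\begin{equation}\label{eq:new}
\rho+2q+\nu(W)\ \ge\ \tfrac{13}{27}\,\opt(G).
\end{equation}
The ratio thus increases from $0.444\ldots$ to $0.481\ldots$\,. No method that
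relies on triangles can exceed $1/2$, as quadrangulations show.

The tool behind~\eqref{eq:new} comes from Masbaum and Vaintrob~\cite{MV}. They
attach to each edge $\{i,j,k\}$ of a three-graph a variable $y_{ijk}$,
antisymmetric in its indices, and form the skew-symmetric matrix
\begin{equation}\label{eq:Lambda}
\Lambda=(\lambda_{ij}),\qquad \lambda_{ij}=\sum_k y_{ijk}.
\end{equation}
When one row and the matching column are removed, the monomials of the Pfaffian
correspond to the spanning trees. The difficult instances of our problem are
far from having spanning trees of triangles, so that $\Lambda$ has a large
kernel. We regard a basis of this kernel as a system of coordinates for the
vertices of $G$. In the resulting configuration of points \emph{every triangle
of $G$ is collinear}, and this can be combined with planarity.

For example, if $G$ is a diamond with spine $\{1,2\}$, and $a=y_{123}$,
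$b=y_{124}$, then
\[
\Lambda=\begin{pmatrix}
0&a+b&-a&-b\\ -a-b&0&a&b\\ a&-a&0&0\\ b&-b&0&0
\end{pmatrix}.
\]
The kernel is spanned by $(1,1,1,1)$ and $(0,0,b,-a)$. It places the four
vertices on a line, with the two ends of the spine at the same point. Edges
that collapse in this way are our candidates for spines.

In Section~\ref{sec:background} we discuss earlier work and
deduce~\eqref{eq:new} from the main theorem. Section~\ref{sec:def} contains the
definitions and the algorithm. In Section~\ref{sec:pf} we study the kernel of
$\Lambda$ and its behavior under contraction. In Section~\ref{sec:plane} we cut
a plane subgraph along the collapsed edges and estimate the pieces. The main
theorem is proved in Section~\ref{sec:main}.

\section{Planar subgraphs, triangular faces, and matroid parity}
\label{sec:background}

This section describes the context of our result and its consequences. The
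later sections do not depend on it.

Maximum Planar Subgraph is NP-hard~\cite{LG} and even Max SNP-hard~\cite{CFFK}.
A spanning forest gives ratio $1/3$, and a greedily chosen forest of triangles
gives $7/18$~\cite{CFFK}. The ratio $4/9$ requires a largest forest, which is
found by Lov\'asz's matroid parity algorithm~\cite{Lo80,GS}. Caracciolo,
Masbaum, Sokal and Sportiello~\cite{CMSS} later used the
matrix~\eqref{eq:Lambda} in a randomized test for a spanning tree in a
three-graph.

Chalermsook and Schmid~\cite{CS} took up the question of overcoming $4/9$. They
proposed diamonds as building blocks, and obtained ratio $13/33$ by a greedy
algorithm. They also introduced the Maximum Planar Triangles problem, which
asks for a plane subgraph with the largest number of triangular faces. Write
$f_3(H)$ for the number of such faces of $H$. Chalermsook, Schmid and
Uniyal~\cite{CSU} proved the sharp inequality
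\begin{equation}\label{eq:sixth}
f_3(H)\le 6\nu\qquad\text{for every plane subgraph $H$ of $G$}.
\end{equation}
It gives ratio $1/6$ for their problem and implies~\eqref{eq:old}. (A short
proof of~\eqref{eq:sixth} appears along the way in
Corollary~\ref{cor:sixth}.) We know of no earlier improvement of either $4/9$
or $1/6$ for general graphs.

\begin{theorem}\label{thm:approx}
There is a deterministic polynomial time algorithm which, given a simple graph
$G$, finds a plane subgraph with at least $\frac{13}{27}\opt(G)$ edges and at
least $\frac29 f_3(H)$ triangular faces, for every plane subgraph $H$ of $G$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:alg}, our algorithm finds a plane subgraph with
$\rho+\gamma$ edges and at least $\gamma$ triangular faces, where
$\gamma=2q+\nu(W)$. Lemma~\ref{lem:adm}(i) gives $q+\nu(W)\ge\nu$. Hence, by
Theorem~\ref{thm:main} and~\eqref{eq:sixth},
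\[
\gamma=\tfrac16\bigl(10q+4\nu(W)\bigr)+\tfrac13\bigl(q+\nu(W)\bigr)
\ge\bigl(\tfrac16+\tfrac1{18}\bigr)f_3(H)=\tfrac29 f_3(H).
\]
Now let $H$ be a plane subgraph with $m=\opt(G)$ edges. If $H$ is a forest,
then $m\le\rho$ and we are done. Otherwise each face has length at least three,
and there are at least $m-\rho$ faces. Adding up their lengths gives
$2m\ge4(m-\rho)-f_3(H)$, that is, $f_3(H)\ge 2m-4\rho$. Since $m\le3\rho$,
\[
\rho+\gamma\ge\rho+\tfrac29(2m-4\rho)=\tfrac19\rho+\tfrac49m\ge\tfrac{13}{27}m.
\qedhere
\]
\end{proof}

The two methods are compared in the following table.

\medskip
\begin{center}
{\small
\begin{tabular}{|l|c|c|}
\hline
Pieces & triangles & triangles and diamonds\\
Bound on triangular faces & $f_3\le6\nu$ & also $f_3\le10q+4\nu(W)$\\
Ratio for triangular faces & $1/6$ & $2/9$\\
Ratio for edges & $4/9$ & $13/27$\\
\hline
\end{tabular}}
\end{center}

\section{Triangles and diamonds}\label{sec:def}

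\subsection{Basic definitions}

Fix a simple graph $G$ with vertex set $V$, and put $n=|V|$. Let
$\KK=\mathbb Q(y_t)$ be the field of rational functions with one variable $y_t$
for each triangle $t$ of $G$. Let $F$ be the space of functions $V\to\KK$
modulo constants, so that $\dim F=n-1$. An edge $e=uv$, oriented arbitrarily,
defines the linear form
\[
d_e(g)=d_{uv}(g)=g(v)-g(u)
\]
on $F$. For a set $A$ of edges, $\sn A$ denotes the span of the forms $d_e$
with $e\in A$. Its dimension $\rk A$ is the number of edges in a spanning
forest of $A$. We write $\cl A$ for the set of edges $e$ with $d_e\in\sn A$,
and $F_A\subset F$ for the common kernel of $\sn A$. Passing from $F$ to $F_A$
amounts to contracting $A$. We abbreviate $A\cup\{e\}$ to $A+e$.

By Euler's formula, the edge set $B$ of a planar subgraph of $G$ satisfies
\begin{equation}\label{eq:euler}
|B|\le3\rk B .
\end{equation}

\subsection{Forests}

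\begin{definition}
A set $T$ of triangles is a \emph{forest modulo $A$} if adding all their edges
to $A$ increases its rank by $2|T|$. The largest size of such a set is denoted
by $\nu(A)$. We put $\nu=\nu(\emptyset)$.
\end{definition}

Represent each triangle by private copies of two of its edges. Finding a
largest forest modulo $A$ is then an instance of the matroid parity problem for
the graphic matroid of $G/A$. It can therefore be done in deterministic
polynomial time~\cite{Lo80,GS}.

\subsection{The algorithm}

A \emph{diamond} consists of two triangles $uva$ and $uvb$ of $G$ with
$a\ne b$. Its \emph{spine} is the edge $uv$, and its \emph{wings} are $ua$ and
$ub$. (It will not matter which end of the spine is called $u$.)

\begin{definition}
Given $q$ diamonds, let $S$ be the set of their spines, $P$ the set of their
wings, and $W=S\cup P$. The family is \emph{admissible} if
\[
\rk W=3q\qquad\text{and}\qquad\nu(W)=\nu(S).
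\]
It is \emph{maximal} if, in addition, no diamond can be added to it so that it
stays admissible.
\end{definition}

\begin{proposition}\label{prop:alg}
One can find in deterministic polynomial time a maximal admissible family,
together with a plane subgraph of $G$ that has $\rho+2q+\nu(W)$ edges and at
least $2q+\nu(W)$ triangular faces.
\end{proposition}

\begin{proof}
Start from the empty family and add diamonds while possible. There are at most
$n/3$ additions and $O(n^4)$ diamonds, and each test needs two matroid parity
computations. Next add a largest forest of triangles modulo $W$. Finally add
single edges between different components until the rank is $\rho$.

By the rank conditions, the vertices of each piece lie in pairwise different
components of the union of the preceding pieces. So the pieces are the blocks
of the resulting graph. This graph can be drawn with all vertices on the outer
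face, and then each triangle of each piece bounds a face. A diamond contributes
two edges more than its rank, and a triangle contributes one more.
\end{proof}

\subsection{Selections}

Let $B_1,\dots,B_m$ be finite sets of vectors in a vector space. A
\emph{selection} is a choice of at most one vector from each $B_i$. Its
\emph{rank} is the dimension of its span.

\begin{lemma}\label{lem:rado}
\textup{(i)} The largest rank of a selection equals
\[
\min_{I\subset\{1,\dots,m\}}
\Bigl(\dim\operatorname{span}\bigcup_{i\in I}B_i+m-|I|\Bigr).
\]
\textup{(ii)} The span of any selection is contained in the span of a selection
of largest rank.
\end{lemma}

\begin{proof}
Part (i) is the defect form of Rado's theorem~\cite{Rado,Perfect}. For (ii),
let $J$ be a selection. Among the linearly independent selections of largest
rank, take one, $J^*$, that makes the same choice as $J$ for as many indices as
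possible. Suppose that $J$ chooses $v\in B_i$ and that $v$ is outside the span
of $J^*$. Make $v$ the $i$th choice of $J^*$. This increases either its rank or
its agreement with $J$, a contradiction.
\end{proof}

\section{Pfaffians and kernels}\label{sec:pf}

\subsection{The rank formula}

Order the vertices of each triangle $t=(i,j,k)$, and put $y_{ijk}=y_t$. The
matrix~\eqref{eq:Lambda} has zero row sums, and the two-form that it defines on
$F$ is
\[
\Lambda=\sum_t y_t\,\omega_t,\qquad \omega_t=d_{ij}\wedge d_{ik}.
\]
Reordering the vertices changes $\omega_t$ by at most a sign. In particular,
for $t=uva$,
\begin{equation}\label{eq:page}
\omega_t(g,\cdot\,)=\pm\, d_{ua}(g)\,d_{uv}\qquad\text{whenever }d_{uv}(g)=0,
\end{equation}
with a sign that does not depend on $g$. Denote the kernel of the restriction
of $\Lambda$ to $F_A$ by
\[
N_A=\{g\in F_A:\ \Lambda(g,h)=0\text{ for all }h\in F_A\}.
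\]

\begin{lemma}\label{lem:rank}
One has $\dim N_A=n-1-\rk A-2\nu(A)$.
\end{lemma}

\begin{proof}
Since $\omega_t\wedge\omega_t=0$,
\begin{equation}\label{eq:power}
\frac{\Lambda^{k}}{k!}=\sum_{|T|=k}\ \prod_{t\in T}y_t\ \bigwedge_{t\in T}\omega_t .
\end{equation}
The term indexed by $T$ is non-zero on $F_A$ exactly when $T$ is a forest
modulo $A$, and different terms carry different monomials. The rank of a
two-form is twice the largest $k$ for which its $k$th power is non-zero. So
$\Lambda$ has rank $2\nu(A)$ on $F_A$.
\end{proof}

For $2k=n-1$, the expansion~\eqref{eq:power} is that of the Pfaffian-tree
polynomial of~\cite{MV}. The rank formula holds for every linear matroid parity
problem, as Lov\'asz showed in~\cite{Lo79}.

\subsection{Flat edges}

\begin{definition}
An edge $e$ is \emph{flat for $A$} if $d_e$ vanishes on $N_A$. A triangle is
flat if all its edges are. A triangle with exactly one flat edge is a
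\emph{page}, and that edge is its \emph{spine}.
\end{definition}

Every edge of $\cl A$ is flat, and a triangle with two flat edges is flat.

\begin{lemma}\label{lem:contract}
\textup{(i)} If $e$ is not flat for $A$, then $N_{A+e}=N_A\cap\ker d_e$ and
$\nu(A+e)=\nu(A)$.

\textup{(ii)} If $e\notin\cl A$ is flat for $A$, then $N_{A+e}$ contains $N_A$
as a hyperplane, and $\nu(A+e)=\nu(A)-1$.
\end{lemma}

\begin{proof}
In case (i) we have $F_A=F_{A+e}+N_A$, which gives the formula for $N_{A+e}$.
In case (ii) the restriction of $d_e$ to $F_A$ is non-zero and vanishes on
$N_A$. It therefore equals $\Lambda(g,\cdot\,)$ for some
$g\in F_A\setminus N_A$, and $d_e(g)=\Lambda(g,g)=0$. An element $h$ of
$F_{A+e}$ lies in $N_{A+e}$ exactly when $\Lambda(h,\cdot\,)$ is a multiple of
$d_e$ on $F_A$. Thus $N_{A+e}=N_A+\KK g$. The statements about $\nu$ follow
from Lemma~\ref{lem:rank}.
\end{proof}

In~\cite{MV}, the derivative of the Pfaffian with respect to $y_t$ describes
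the contraction of $t$. We apply the same derivative
$\partial_t=\partial/\partial y_t$ to the kernel. It commutes with every $d_e$
and preserves $F_A$, which has a basis defined over $\mathbb Q$. Let $g\in N_A$.
Differentiating $\Lambda(g,h)=0$ for $h$ in such a basis gives
\begin{equation}\label{eq:diff}
\Lambda(\partial_tg,h)=-\omega_t(g,h)\qquad\text{for all }h\in F_A .
\end{equation}

\begin{lemma}[Collinearity]\label{lem:line}
The restrictions to $N_A$ of the forms $d_e$, where $e$ runs through the edges
of a triangle, span a space of dimension at most one.
\end{lemma}

\begin{proof}
For $h\in N_A$ the left side of~\eqref{eq:diff} is zero. So $\omega_t$
vanishes on $N_A$.
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
If $e$ is the spine of a page for $A$, then $N_A\subset N_{A+e}$, and the same
edges are flat for $A$ and for $A+e$.
\end{lemma}

\begin{proof}
We may assume $e\notin\cl A$. The inclusion is then part of
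Lemma~\ref{lem:contract}(ii), and it shows that non-flat edges stay non-flat.
Let $t=uva$ be the page, where $e=uv$, and choose $g\in N_A$ with
$d_{ua}(g)\ne0$. If $e'$ is flat for $A$, then
$d_{e'}(\partial_tg)=\partial_t(d_{e'}(g))=0$. In particular
$\partial_tg\in F_{A+e}$. By~\eqref{eq:diff} and~\eqref{eq:page},
$\Lambda(\partial_tg,\cdot\,)$ is a non-zero multiple of $d_e$ on $F_A$. Hence
$N_{A+e}=N_A+\KK\,\partial_tg$, and every such $d_{e'}$ vanishes on this space.
\end{proof}

Lemma~\ref{lem:line} is the usual first order condition at a matrix of largest
rank in a linear space of matrices (see~\cite{Lo89}). Lemma~\ref{lem:stable} is
an analogue of the stability lemma in the Gallai--Edmonds theory~\cite{LP}.

\subsection{Contracting all spines}\label{sec:X}

Fix $A$, and let $K$ be the set of spines of all pages for $A$. Put
\[
X=N_{A\cup K},\qquad r=\rk(A\cup K)-\rk A .
\]
Contract the edges of $K$ one at a time. Lemmas~\ref{lem:contract}
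and~\ref{lem:stable} show that $A$ and $A\cup K$ have the same flat edges, that
$N_A\subset X$, and that
\begin{equation}\label{eq:X}
\dim X=\dim N_A+r,\qquad r=\nu(A)-\nu(A\cup K)\le\nu(A).
\end{equation}

Let $L$ be the $r$-dimensional space of linear forms on $F_A$ that vanish on
$F_{A\cup K}$. For $B\subset K$ we write $\sn B_L$ for the image of $\sn B$ in
$L$. Consider the linear map
\[
\Psi\colon X\to L,\qquad \Psi g=\Lambda(g,\cdot\,)|_{F_A}.
\]
Its kernel is $N_A$, so it is onto by~\eqref{eq:X}. Directly from the
definitions,
\begin{equation}\label{eq:pre}
\Psi^{-1}\sn e_L\subset N_{A+e}\qquad\text{for }e\in K .
\end{equation}

Let $\KK_0\subset\KK$ be the subfield generated by the variables of the
triangles that have no edge in $K$. For all other triangles, $\omega_t$
vanishes on $F_{A\cup K}$. Hence $X$ is defined over $\KK_0$. For a page
$t=uva$ with spine $e_t=uv$, let $w_t\ne0$ be the restriction of $d_{ua}$ to
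$X$. A triangle with an edge in $K$ is either flat or a page. So,
by~\eqref{eq:page}, if $g\in X$ is defined over $\KK_0$, then
\begin{equation}\label{eq:Psi}
\Psi g=\psi_0(g)+\sum_{\text{pages }t}\pm\, y_t\,w_t(g)\,d_{e_t},
\end{equation}
where $\psi_0(g)\in L$ is defined over $\KK_0$.

\begin{lemma}\label{lem:replace}
Let $Y\subset X$ be a subspace and $\xi\in X$ a vector, both defined over
$\KK_0$. Let $t$ be a page such that $w_t$ vanishes on $Y$ but not on $\xi$.
If $B\subset K$ and $\Psi Y+\sn{B+e_t}_L=L$, then
$\Psi(Y+\KK\xi)+\sn B_L=L$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Psi}, the space $\Psi Y+\sn B_L$ is spanned by vectors that do not
involve $y_t$. If it is not all of $L$, it is the kernel of a linear form
$\varphi$ that does not involve $y_t$, and $\varphi(d_{e_t})\ne0$. Then
$\varphi(\Psi\xi)$ is a polynomial of degree exactly one in $y_t$. In
particular, it is not zero.
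\end{proof}

\section{Clusters in a plane subgraph}\label{sec:plane}

We keep the notation of Section~\ref{sec:X}; ``flat'' means flat for $A$. Let
$H$ be a subgraph of $G$ drawn on the sphere. It need not be connected. We
assume that it contains all vertices of $G$ and has at least one triangular
face, and we write $f_3=f_3(H)$. The \emph{length} $\ell(\alpha)$ of a face
$\alpha$ is the number of edge sides on its boundary. Faces of length three are
\emph{triangular}, and all the others, which have length at least four, are
\emph{long}. With $\rk H=\rk E(H)$, Euler's formula gives
\begin{equation}\label{eq:long}
\sum_{\alpha\text{ long}}\bigl(\ell(\alpha)-2\bigr)=2\rk H-2-f_3 .
\end{equation}

\subsection{The dimension of a cluster}

\begin{definition}
Delete from the dual graph of $H$ the duals of the flat edges. A component of
the remaining graph that has at least one edge is called a \emph{cluster}. For
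a cluster $\Phi$, let $U_\Phi\subset X^*$ be the span of the restrictions of
the forms $d_e$, where $e$ runs through the edges dual to those of $\Phi$.
\end{definition}

Thus the vertices of a cluster are faces of $H$. Loops and multiple edges may
occur, and a loop counts twice in the degree.

\begin{lemma}\label{lem:ears}
For every cluster $\Phi$,
\[
\dim U_\Phi\le1+\frac12\sum_{\alpha\in\Phi\text{ long}}
\bigl(\deg_\Phi\alpha-2\bigr).
\]
\end{lemma}

\begin{proof}
The increments of a function around a face add up to zero. So for $g\in X$ the
values $d_e(g)$, placed on suitably oriented dual edges, form a circulation on
$\Phi$. These circulations form a space $Z$ of dimension $k=\dim U_\Phi$.
Choose subspaces
\[
Z=Z_k\supset Z_{k-1}\supset\dots\supset Z_0=0,
\]
where $Z_{j-1}$ consists of the elements of $Z_j$ vanishing on one chosen edge
in the support of $Z_j$. Let $\Gamma_j$ be the graph formed by the support of
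$Z_j$. Then $\Gamma_0$ is empty, $\Gamma_k=\Phi$, and $\Gamma_j$ properly
contains $\Gamma_{j-1}$. These graphs have two further properties.
\begin{itemize}
\item[(a)] $\Gamma_j$ has no bridge, because a circulation vanishes on bridges.
In particular its degrees are at least two.
\item[(b)] If a triangular face belongs to $\Gamma_j$, so do all the edges of
$\Phi$ incident with it. Indeed, by Lemma~\ref{lem:line} applied to $A\cup K$,
the corresponding forms are non-zero multiples of each other on $X$.
\end{itemize}
Let $c_j$ be the number of components of $\Gamma_j$, and put
\[
\pi_j=c_j+\frac12\sum_{\alpha\in\Gamma_j\text{ long}}
\bigl(\deg_{\Gamma_j}\alpha-2\bigr).
\]
Since $\pi_0=0$, it is enough to show that $\pi_j\ge\pi_{j-1}+1$.

Call the vertices and edges of $\Gamma_j$ outside $\Gamma_{j-1}$ \emph{new}.
By (a), new vertices contribute non-negative terms. A component of $\Gamma_j$
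without new edges causes no change. Consider a component with a new edge, and
suppose that it contains $m$ components of $\Gamma_{j-1}$. If $m=0$, it
increases $\pi$ by at least one. If $m\ge1$, each of the $m$ old components
carries an end of a new edge, and by (a) it carries at least two such ends. By
(b), these ends are at long faces. So the second term of $\pi$ increases by at
least $m$, while the first decreases by $m-1$.
\end{proof}

\subsection{The boundary of a cluster}

Let $\partial\Phi$ be the set of edges of $H$ with exactly one side in a face
of $\Phi$. All these edges are flat. Let $E_\Phi\subset\partial\Phi$ consist of
the edges for which that face is triangular. Such a face has a non-flat edge,
so it is a page $t$. Hence $E_\Phi\subset K$ and $w_t\in U_\Phi$. An edge
belongs to at most two of the sets $E_\Phi$. For a family $\cG$ of clusters,
write $E_\cG=\bigcup_{\Phi\in\cG}E_\Phi$. Finally, put
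\[
\tau=\codim\Bigl(\sum_\Phi U_\Phi\subset X^*\Bigr)
+\sum_\Phi\bigl(\dim U_\Phi-1\bigr),
\]
where both sums are over all clusters.

\begin{proposition}\label{prop:count}
For every family $\cG$ of clusters,
\[
\tau+|\cG|\ \le\ n-1-\frac{f_3}2+\frac13\sum_{\Phi\in\cG}|E_\Phi| .
\]
\end{proposition}

\begin{proof}
Let $s_\Phi=|\partial\Phi\setminus E_\Phi|$. These edges lie on long faces of
$\Phi$ and do not count towards their degrees in $\Phi$. So
Lemma~\ref{lem:ears} and~\eqref{eq:long} give
\[
\sum_\Phi\Bigl(\dim U_\Phi-1+\frac{s_\Phi}2\Bigr)\le\rk H-1-\frac{f_3}2 .
\]
The space $\sum U_\Phi$ contains the restriction of $d_e$ for every edge $e$ of
$H$. Its codimension is therefore at most $n-1-\rk H$, and
\[
\tau\le n-2-\frac{f_3}2-\frac12\sum_\Phi s_\Phi .
\]
If some cluster contains all the faces, it is the only cluster. Otherwise each
$\partial\Phi$ is non-empty and has even degree at every vertex. It then
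contains a cycle, and so has at least three edges. In both cases
$|\cG|\le1+\frac13\sum_{\Phi\in\cG}(|E_\Phi|+s_\Phi)$. Add the last two
inequalities.
\end{proof}

This already recovers the theorem of~\cite{CSU}.

\begin{corollary}\label{cor:sixth}
One has $f_3\le6\nu$.
\end{corollary}

\begin{proof}
Take $A=\emptyset$, and let $\cG$ consist of all clusters. Then
$\dim X\le\tau+|\cG|$, and $\sum|E_\Phi|\le2|E_\cG|\le6r$ by~\eqref{eq:euler}.
Lemma~\ref{lem:rank}, \eqref{eq:X} and Proposition~\ref{prop:count} give
\[
n-1-2\nu+r\le n-1-\tfrac12f_3+2r .
\]
So $f_3\le4\nu+2r\le6\nu$.
\end{proof}

\subsection{Two clusters with a common edge}

The next lemma is the step at which planarity produces a diamond.

\begin{lemma}\label{lem:planar}
Let $\cG$ be a family of clusters such that
\begin{equation}\label{eq:hall}
\Delta(\cX):=\rk E_\cG-\rk E_{\cG\setminus\cX}\le|\cX|-1
\end{equation}
for every non-empty $\cX\subset\cG$. Let $e\in E_{\Phi_1}\cap E_{\Phi_2}$,
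where $\Phi_1,\Phi_2\in\cG$ are distinct. Then there is a selection $J'$ from
the sets $E_\Phi$, $\Phi\in\cG\setminus\{\Phi_1,\Phi_2\}$, such that
$\sn{J'+e}=\sn{E_\cG}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rado}(i) in the space $\sn{E_\cG}/\sn e$. It shows that we
need only prove
\begin{equation}\label{eq:need}
\rk(E_\cY+e)\ge\rk E_\cG-|\cX|+2
\end{equation}
for each partition $\cG=\cX\sqcup\cY$ with $\Phi_1,\Phi_2\in\cX$. If
$e\notin\cl E_\cY$, this follows at once from~\eqref{eq:hall}.

Suppose that $e\in\cl E_\cY$. The two sides of $e$ belong to $\Phi_1$ and
$\Phi_2$, so $e\notin E_\cY$, and there is a cycle $C\subset E_\cY+e$ through
$e$. It divides the sphere into two closed discs $D_1$ and $D_2$. All edges of
$C$ are flat, so each cluster lies in one of the discs, and $\Phi_1$ and
$\Phi_2$ lie in different ones. This splits $\cX$ into non-empty parts $\cX_1$
and $\cX_2$, with $E_{\cX_i}$ contained in $D_i$.

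If $B_i$ is a set of edges in $D_i$ that contains $C$, for $i=1,2$, then
\[
\rk(B_1\cup B_2)=\rk B_1+\rk B_2-\rk C,
\]
since the two graphs meet exactly in the connected graph $C$. Let $B_i$ consist
of $C$ and the edges of $E_\cY$ in $D_i$, and put
$\delta_i=\rk(B_i\cup E_{\cX_i})-\rk B_i$. As $C\subset\cl E_\cY$, adding $C$
does not change the rank of a set containing $E_\cY$. Apply the last formula to
$E_\cY$, $E_{\cY\cup\cX_1}$, $E_{\cY\cup\cX_2}$ and $E_\cG$. We find that
$\Delta(\cX_i)=\delta_i$ and $\Delta(\cX)=\delta_1+\delta_2$.
By~\eqref{eq:hall}, it follows that $\Delta(\cX)\le|\cX|-2$, which
is~\eqref{eq:need}.
\end{proof}

\section{The Diamond Theorem}\label{sec:main}

Fix an admissible family of $q$ diamonds, with $S$, $P$ and $W$ as in
Section~\ref{sec:def}. From now on we use the notation of
Sections~\ref{sec:X} and~\ref{sec:plane} with $A=W$. We first express
admissibility in terms of kernels.

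\begin{lemma}\label{lem:adm}
\textup{(i)} One has $\nu(W)\ge\nu-q$.

\textup{(ii)} One has $\sn K\cap\sn W\subset\sn S$.

\textup{(iii)} Let $e=uv\in K\setminus\cl S$. Suppose that $uva$ and $uvb$ are
triangles of $G$, and that $d_{ua}$ and $d_{ub}$ are linearly independent on
$N_{W+e}$. Then these triangles form a diamond whose addition leaves the family
admissible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:contract}, contracting one edge lowers $\nu$ by at most one.
So $\nu(W)=\nu(S)\ge\nu-q$, which is (i).

Starting from $S$, contract the $2q$ wings one at a time. Each raises the rank
and none lowers $\nu$, so each falls under Lemma~\ref{lem:contract}(i). Hence
the forms of the wings are linearly independent on $N_S$, and $N_W$ is their
common kernel in $N_S$.

Every $e\in K$ is flat for $S$. Otherwise, take a page for $W$ with spine $e$.
By Lemma~\ref{lem:line}, the forms of its other edges would be multiples of
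$d_e$ on $N_S$. They would then vanish on $N_W$, which is impossible for a
page. Now write an element of $\sn K\cap\sn W$ as $\sigma+\pi$, with
$\sigma\in\sn S$ and $\pi\in\sn P$. Then $\pi$ vanishes on $N_S$, so $\pi=0$.
This proves (ii).

In (iii), the edge $e$ is flat for both $S$ and $W$, and by (ii) it is not in
$\cl W$. So Lemma~\ref{lem:contract}(ii) gives
\[
\nu(W+e)=\nu(W)-1=\nu(S)-1=\nu(S+e).
\]
By the independence assumption, $a\ne b$, and Lemma~\ref{lem:contract}(i)
applies to $ua$ and then to $ub$. Their contraction raises the rank from $3q+1$
to $3q+3$ and does not change $\nu$.
\end{proof}

We can now prove the result on which Theorem~\ref{thm:approx} depends.

\begin{theorem}\label{thm:main}
If the admissible family is maximal, then every plane subgraph $H$ of $G$
satisfies
\[
f_3(H)\ \le\ 10q+4\nu(W).
\]
\end{theorem}

\begin{proof}
We may assume that $H$ is as in Section~\ref{sec:plane}. By
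Lemma~\ref{lem:rank}, $\dim N_W=n-1-3q-2\nu(W)$. So we have to show that
\begin{equation}\label{eq:goal}
\dim N_W\le n-1-\tfrac12f_3+2q .
\end{equation}

We begin by choosing clusters that behave independently. For a family $\cF$ of
clusters, let $X^\cF\subset X$ be the common kernel of the spaces $U_\Phi$,
$\Phi\in\cF$. It is defined over $\KK_0$. Let $J$ be a selection from the sets
$E_\Phi$, $\Phi\in\cF$. Call the pair $(\cF,J)$ \emph{free} if
\begin{itemize}
\item[(a)] the sum of the spaces $U_\Phi$, $\Phi\in\cF$, is direct, and
\item[(b)] $\Psi X^\cF+\sn J_L=L$.
\end{itemize}
The empty pair is free, since $\Psi$ is onto. Take a free pair with $|\cF|$ as
large as possible. By Lemma~\ref{lem:rado}(ii), we may assume that
$j=\dim\sn J_L$ is the largest rank in $L$ of any selection from these sets.

We claim that
\begin{equation}\label{eq:one}
\dim N_W\le\tau+|\cF|-j .
\end{equation}
Let $R=\{g\in X^\cF:\Psi g\in\sn J_L\}$. By (a), (b) and~\eqref{eq:X},
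\[
\dim R=\dim N_W-\sum_{\Phi\in\cF}\dim U_\Phi+j .
\]
Suppose that the restriction map $U_\Phi\to R^*$ is injective for some
$\Phi\notin\cF$. Then $\cF\cup\{\Phi\}$ satisfies (a). Moreover
$X^\cF=X^{\cF\cup\{\Phi\}}+R$ and $\Psi R\subset\sn J_L$, so (b) holds as well.
This contradicts the choice of $\cF$. Thus the image of $U_\Phi$ in $R^*$ has
dimension at most $\dim U_\Phi-1$ for $\Phi\notin\cF$, and it is zero for
$\Phi\in\cF$. Since $R^*$ is a quotient of $X^*$,
\[
\dim R\le\codim\Bigl(\sum_\Phi U_\Phi\subset X^*\Bigr)
+\sum_{\Phi\notin\cF}\bigl(\dim U_\Phi-1\bigr),
\]
and~\eqref{eq:one} follows.

Next, among the subfamilies $\cG\subset\cF$ that maximize $|\cG|-\rk E_\cG$,
choose one that is minimal under inclusion. It satisfies~\eqref{eq:hall}. By
Lemma~\ref{lem:rado}(i), some selection from the sets $E_\Phi$, $\Phi\in\cF$,
has rank $|\cF|-|\cG|+\rk E_\cG$ in $\sn K$. The kernel of the map
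$\sn K\to L$ is $\sn K\cap\sn W$, which has dimension at most $q$ by
Lemma~\ref{lem:adm}(ii). Hence $j\ge|\cF|-|\cG|+\rk E_\cG-q$,
and~\eqref{eq:one} gives
\begin{equation}\label{eq:two}
\dim N_W\le\tau+|\cG|-\rk E_\cG+q .
\end{equation}

Now we use the maximality of the family of diamonds. We claim that
\begin{equation}\label{eq:three}
E_{\Phi_1}\cap E_{\Phi_2}\subset\cl S
\qquad\text{for distinct }\Phi_1,\Phi_2\in\cG .
\end{equation}
Let $e$ be an edge in this intersection, and let $t_1\in\Phi_1$ and
$t_2\in\Phi_2$ be the two faces at $e$. Take the selection $J'$ given by
Lemma~\ref{lem:planar}, and add to it the choices that $J$ makes for the
clusters in $\cF\setminus\cG$. The result $J''$ makes no choice for $\Phi_1$ or
$\Phi_2$, and $\sn{J''+e}$ contains $\sn J$. So, by (b),
\[
\Psi X^\cF+\sn{J''+e}_L=L .
\]

For each cluster $\Phi$ for which $J''$ chooses an edge, let $t_\Phi$ be the
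face of $\Phi$ at that edge. It is a page, and $0\ne w_{t_\Phi}\in U_\Phi$. By
(a), there is a vector $\xi_\Phi\in X^{\cF\setminus\{\Phi\}}$, defined over
$\KK_0$, with $w_{t_\Phi}(\xi_\Phi)\ne0$. The form $w_{t_\Phi}$ vanishes on
$X^\cF$ and on all the other vectors $\xi_{\Phi'}$. We can therefore use
Lemma~\ref{lem:replace} to exchange the chosen edges, one after another, for
the vectors $\xi_\Phi$. The space $Y$ spanned by $X^\cF$ and these vectors then
satisfies $\Psi Y+\sn e_L=L$. Consequently,
\[
X=Y+\Psi^{-1}\sn e_L .
\]
The forms $w_{t_1}\in U_{\Phi_1}$ and $w_{t_2}\in U_{\Phi_2}$ vanish on $Y$,
and by (a) they are linearly independent on $X$. So they are independent on
$\Psi^{-1}\sn e_L$, which lies in $N_{W+e}$ by~\eqref{eq:pre}. If $e$ were not
in $\cl S$, Lemma~\ref{lem:adm}(iii) would allow us to add the diamond
$t_1\cup t_2$. This proves~\eqref{eq:three}.

It remains to count edges. By~\eqref{eq:three} and~\eqref{eq:euler},
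\[
\sum_{\Phi\in\cG}|E_\Phi|\le|E_\cG|+|E_\cG\cap\cl S|\le3\rk E_\cG+3q .
\]
Proposition~\ref{prop:count} now gives
\[
\tau+|\cG|-\rk E_\cG\le n-1-\tfrac12f_3+q .
\]
Together with~\eqref{eq:two}, this is~\eqref{eq:goal}.
\end{proof}

\begin{remark}
The subgraph $H$ and the field $\KK$ occur only in the analysis. The algorithm
needs nothing beyond the numbers $\nu(A)$ and one largest forest. The guarantee
holds whatever the order in which the diamonds are tried.
\end{remark}

\begin{remark}
On a planar quadrangulation without triangles, the algorithm returns $n-1$ of
the $2n-4$ edges. Its worst-case ratio therefore lies between $13/27$ and
$1/2$, and we have not determined it. The computation in the proof of
Theorem~\ref{thm:approx} would give $1/2$ for a family of diamonds satisfying
$f_3(H)\le8q+4\nu(W)$. Whether ratio $1/2$ can be reached in polynomial time is
left open.
\end{remark}

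\end{document}
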